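\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\title{Failure of single parameter scaling \\
for localized random media in dimension $d\geq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\EE}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Ll}{{\cal L}}
\newcommand{\Xx}{{\cal X}}
\newcommand{\Yy}{{\cal Y}}
\newcommand{\Qq}{{\cal Q}}
\newcommand{\Gg}{{\cal G}}
\newcommand{\Nn}{{\cal N}}
\newcommand{\Pp}{{\cal P}}
\newcommand{\Tr}{\mbox{\rm Tr}}
\newcommand{\Var}{\mbox{\rm Var}}
\newcommand{\dist}{\mathop{\rm dist}}

\begin{document}

\maketitle

\begin{abstract}
In a one-dimensional random medium the logarithm of the conductance has a
variance proportional to its mean, and single parameter scaling fixes the
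ratio. We prove that no such relation holds for the Anderson model in
dimension $d\geq 2$, at energies inside the spectrum where the fractional
moment bounds are valid. For a cube of side $L$ the mean is of order $L$, but
the variance is $o(L)$. For a long cylinder the variance per unit length tends
to zero as the width grows, while the Lyapunov exponent stays bounded away
from zero. The logarithm of the Green function on $\ZZ^d$ has sublinear
variance as well. The disorder is fixed, and all scattering paths and their
interference are taken into account.
\end{abstract}

\vspace{.5cm}

\section{Introduction and main result}

In the localized regime the conductance $g$ of a disordered sample decays
exponentially with the length $L$. For a chain, $\log g$ obeys a central limit
theorem \cite{BL} with mean $-2\gamma L$ and variance $4\sigma L$, where
$\gamma$ is the Lyapunov exponent. The scaling theory of localization
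\cite{AALR} allows for only one parameter, and this led Anderson, Thouless,
Abrahams and Fisher \cite{ATAF} to the relation $\sigma=\gamma$. Schrader,
Schulz-Baldes and Sedrakyan \cite{SSS} established it to lowest order in the
disorder and found corrections at higher order. The relation also belongs to
the Dorokhov-Mello-Pereyra-Kumar theory of wires with many channels, which has
been derived for certain models \cite{BBD,GR}. In all these cases the sample
is thinner than the localization length.

\vspace{.2cm}

The scaling theory is mainly about higher dimensions, however, and for samples
much wider than the localization length the size of the fluctuations has been
debated. Nguen, Spivak and Shklovskii \cite{NSS} modeled the Green function by
a sum over directed paths with random signs, and Medina, Kardar, Shapir and
Wang \cite{MKSW} related this sum to a directed polymer. For the Anderson
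model the question was studied numerically \cite{SAD,SOP}, and \cite{SOP}
reports a variance of order $L^{2/3}$ in $d=2$. Rigorous results are scarce.
Kotowski and Vir\'ag \cite{KV} found Tracy-Widom fluctuations for a special
hopping model which reduces to a solvable polymer with positive weights, and
Binder, Goldstein and Voda \cite{BGV} studied fluctuations of determinants on
strips. For the Anderson model on $\ZZ^d$ inside the spectrum, we are not
aware of an earlier proof that the variance is even $O(L)$. Here we prove that
it is $o(L)$. Hence the failure of $\sigma=\gamma$, which is a higher order
effect in a weakly disordered chain, is complete in dimension $d\geq 2$: the
ratio of the two sides tends to zero.

\vspace{.2cm}

For first passage percolation, the linear bound is due to Kesten \cite{Kes}
and the sublinear one to Benjamini, Kalai and Schramm \cite{BKS}, who built on
\cite{Tal}. See \cite{BR,DHS} for general distributions and \cite{AZ} for
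polymers. From \cite{BKS} we take the use of hypercontractivity and the
average over translates. The rest of that argument depends on positive
weights, and three new difficulties appear for waves. First, there is no
optimal path whose length bounds the number of relevant sites. We replace it
by an exploration which sorts a sparse set of sites into levels according to
the amplitude reaching them. Sites of one level act in parallel, so each level
adds little to the variance. Second, the Green function has poles and zeros in
every potential value, and these occur at all scales. Third, the amplitude
could be spread over a whole cross section with cancelling signs, and then
hypercontractivity gains nothing. We exclude this by means of the resonances,
which is why the energy has to be in the spectrum. A related effect of heavy
tails on positive polymers was observed by Vargas \cite{Var}.

\vspace{.2cm}

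We now state the results. Let $d\geq 2$ and let $\GG$ be either $\ZZ^d$ or the
cylinder $\ZZ\times(\ZZ/W\ZZ)^{d-1}$, with graph distance $|x-y|$ and
adjacency matrix $\Delta$. The Anderson Hamiltonian is $H=V-\Delta$ with
$V=\mbox{diag}(v_x)$. For a finite set $\Omega\subset\GG$ let $H_\Omega$ be
its restriction and $G_\Omega=(H_\Omega-E)^{-1}$, which exists almost surely.
The real energy $E$ is fixed. Our hypotheses are as follows.

\vspace{.2cm}

\noindent {\bf (H1)} The $v_x$ are i.i.d. with a bounded density $p$, and
$\EE|v_x|^\nu<\infty$ for some $\nu\in(0,1]$.

\vspace{.1cm}

\noindent {\bf (H2)} The density $p$ has a positive lower bound on an open
interval $J$ with $E\in J+(-2d,2d)$.

\vspace{.1cm}

\noindent {\bf (H3)} There are $s\in(0,1)$ and $\mu,C>0$, independent of $W$,
such that for all finite $\Omega\subset\GG$
$$
\EE\,|G_\Omega(x,y)|^s\;\leq\;C\,e^{-4s\mu|x-y|}\;.
$$

\noindent For a uniform, gaussian or Cauchy potential, (H2) just says that $E$
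is in the interior of the spectrum on $\ZZ^d$. Hypothesis (H3) is the usual
fractional moment criterion for localization. It holds at all energies for
large disorder, and also at extreme energies \cite{AM,AW}. It implies that
$G_\Omega(x,y)$ converges in probability as $\Omega\uparrow\GG$, and we denote
the limit by $G_\GG(x,y)$.

\vspace{.2cm}

On the cylinder, let $[i,j]$ stand for the union of the layers $i,\ldots,j$
and let $\Pi_i$ be the projection on the $i$th layer. Attach an ideal
one-dimensional lead, at the center of its band, to each site of the two end
layers of $[1,L]$. The Landauer conductance is then \cite{FL}
$$
g\;=\;4\,\Tr(\Pi_1\Gg\,\Pi_L\Gg^*)\;,
\qquad
\Gg\;=\;(H_{[1,L]}-E-\imath\Pi_1-\imath\Pi_L)^{-1}\;.
$$
Finally set
$$
\varepsilon(n)\;=\;\frac{(\log\log n)^3}{(\log n)^{1/d}}\;.
$$

\begin{theo}
\label{theo-main}
Suppose {\rm (H1)--(H3)}. There are $c,C,W_0>0$ such that for all
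$L\geq W\geq W_0$
$$
cL\;\leq\;-\,\EE\log g\;\leq\;CL\;,
\qquad
\Var(\log g)\;\leq\;C\,\varepsilon(W)\,L\;.
$$
\end{theo}

The case $L=W$ is that of a cube. In the limit $L\to\infty$ one sees that the
Lyapunov exponent $\gamma_W$ governing the conductance stays in a compact
subset of $(0,\infty)$, while $\sigma_W\leq C\varepsilon(W)\to 0$. Thus there
is no relation $\sigma=\phi(\gamma)$ with a positive continuous function
$\phi$. Theorem \ref{theo-main} is deduced from the following result.

\begin{theo}
\label{theo-green}
Suppose {\rm (H1)--(H3)}. There are $C,n_0$ with the following property. Let
$n\geq n_0$, and $W\geq n^{1/6}$ in case of a cylinder. Let
$\Xx,\Yy\subset\GG$ be non-empty sets whose union has diameter at most $n$.
Let $\Omega$ be $\GG$ or a finite set containing the $n^2$-neighborhood of
$\Xx\cup\Yy$. Then
$$
\Var\Big(\log\max_{x\in\Xx,\,y\in\Yy}|G_\Omega(x,y)|\Big)
\;\leq\;C\,\varepsilon(n)\,n\;.
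$$
In particular, $\Var(\log|G_{\ZZ^d}(0,x)|)\leq C\,\varepsilon(|x|)\,|x|$ for
large $|x|$.
\end{theo}

As in \cite{BKS}, the gain over the linear bound is logarithmic, and we do not
reach the conjectured power law. Nor do we contradict the weaker form of the
scaling hypothesis, in which the law of $\log g$ depends on one parameter but
need not be gaussian with a variance proportional to the mean.

\vspace{.2cm}

Sections \ref{sec-prelim} to \ref{sec-explore} contain the tools. The two main
estimates are proved in Sections \ref{sec-separated} and \ref{sec-influence},
and the theorems in the last two sections.

\section{Preliminaries and notations}
\label{sec-prelim}

The positive constants $C,c,\theta$ depend only on $d$, $E$ and the data in
(H1)--(H3), and may change from line to line. The $L^q$ norm of a random
variable is $\|\cdot\|_q$. For vectors, $|\cdot|$ is the euclidean norm and
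$|\cdot|_1$ the $\ell^1$ norm. A set is {\it $\ell$-separated} if its points
have mutual distance at least $\ell$. By greedy coloring, any subset of $\GG$
is a union of $C\ell^d$ such sets.

\vspace{.2cm}

We use Wegner's estimate \cite{Weg,AW} in the following form. If $\Sigma$ is a
real symmetric $N\times N$ matrix and $V$ is diagonal with independent entries
having densities bounded by $\rho$, then
\begin{equation}
\label{eq-wegner}
\PP\big(\|(V-\Sigma)^{-1}\|>t\big)\;\leq\;2\rho N/t\;.
\end{equation}
For $S\subset\Omega$ and $a,b\in\RR^\Omega$, the Schur complement formula
gives
\begin{equation}
\label{eq-schur}
\begin{array}{c}
(G_\Omega)_{SS}=(V_S-\Sigma^S)^{-1}\;,
\qquad
(G_\Omega a)_S=(V_S-\Sigma^S)^{-1}a^S\;,
\\[.2cm]
\langle a,G_\Omega b\rangle
=F^S+\langle a^S,(V_S-\Sigma^S)^{-1}b^S\rangle\;.
\end{array}
\end{equation}
Here $\Sigma^S=E+(\Delta+\Delta G_{\Omega\setminus S}\Delta)_{SS}$,
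$a^S=(a+\Delta G_{\Omega\setminus S}\,a)_S$ and
$F^S=\langle a,G_{\Omega\setminus S}\,b\rangle$, with $G_{\Omega\setminus S}$
extended by zero. None of these depends on the potential in $S$. Taking
$S=\{x,y\}$ shows that $\PP(|G_\Omega(x,y)|>t)\leq C/t$.

\vspace{.2cm}

From now on $n$ is large. We set
$$
R\;=\;\log^2n\;,
\qquad
\Xi\;=\;\exp(\log^{3/2}n)\;,
$$
so that $n^C\ll\Xi$ and $\Xi^C\ll e^{cR}$ for all $C,c$. An event or a number
is {\it negligible} if its probability, or its size, is $O(n^{-N})$ for every
$N$. Given $n^C$ deterministic sets $\Omega$ of size at most $n^C$, outside a
negligible event one has for all of them
\begin{equation}
\label{eq-typical}
|G_\Omega(x,y)|\leq\Xi^{1/2}\;,
\qquad
|G_\Omega(x,y)|\leq e^{-2\mu|x-y|}
\quad\mbox{if }\;|x-y|\geq R/2\;.
\end{equation}

For non-negative random variables and $\rho\geq 1$ we write
$X\preceq_\rho Y$ if $\|\log^+(X/Y)\|_q\leq Cq\rho$ for all $q\geq 1$, where
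$0/0=1$. Up to constants this means $\PP(X>e^{\rho t}\,Y)\leq Ce^{-ct}$. Such
relations can be chained, and then the indices $\rho$ add up. Taking a maximum
over $N$ of them multiplies $\rho$ by $\log(2N)$.

\vspace{.2cm}

Finally, a square integrable function of independent variables has the
orthogonal Efron-Stein decomposition $f=\sum_Tf_T$, where $f_T$ depends on the
variables in $T$ and is centered in each of them \cite{OD}. One has
\begin{equation}
\label{eq-ES}
\EE\,\Var(f\,|\,v_{S^c})\;=\;\sum_{T\cap S\neq\emptyset}\|f_T\|_2^2\;.
\end{equation}
Summing this over the sets $S$ of a partition gives an upper bound on
$\Var(f)$, which is the Efron-Stein inequality.

\section{Estimates on a single block}
\label{sec-block}

Let $r$ be a large integer, to be fixed in the next proof. Let $Q_y$ be the
cube $y+[-r,r]^d$ and let the {\it block} $B_y$ consist of $Q_y$ and all its
neighbors. We assume $W\geq 2r+4$, so that every site of $B_y\setminus Q_y$
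has exactly one neighbor in $Q_y$. For a block $B\subset\Omega$ with cube $Q$,
the matrix $V_B-\Sigma^B$ has the form
$$
M\;=\;H_B-E-\Gamma\;,
$$
where $\Gamma$ is real symmetric and has entries only between sites of
$B\setminus Q$. Set $\kappa=2+\|\Gamma\|$.

\begin{lemma}
\label{lem-block}
Let such a $\Gamma$, unit vectors $a,b\in\RR^B$ and $F_0\in\RR$ be fixed, and
set $X=\langle a,M^{-1}b\rangle$. Then for $t>0$, $x\in Q$ and $u\in\RR$:

\vspace{.1cm}

\noindent {\rm (i)} $\PP(|(M^{-1}a)(x)|\leq t)\leq\kappa^Ct^\theta$.

\vspace{.1cm}

\noindent {\rm (ii)} $\PP(|F_0+X|\leq t)\leq\kappa^Ct^\theta$.

\vspace{.1cm}

\noindent {\rm (iii)} $1-|\EE\,e^{\imath uX}|\geq\kappa^{-C}\min\{1,|u|\}$.
\end{lemma}

\noindent {\bf Proof.} (i) The function $P_a=\det(M)\,(M^{-1}a)(x)$ is a
polynomial in $v_B$, affine in each variable and independent of $v_x$. We
claim that one of its coefficients has modulus at least $\kappa^{-C}$. For
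$z\in B$ choose a shortest path $x=z_0,\ldots,z_k=z$ with
$z_0,\ldots,z_{k-1}\in Q$. The restriction of $M$ to this path is tridiagonal
with off-diagonal entries $-1$. By Cramer's rule, the coefficient in $P_a$ of
the product of all potential values off the path is
$$
\sum_{j=0}^ka(z_j)\,\det M_{\{z_{j+1},\ldots,z_k\}}\;.
$$
In this expression the monomial $v_{z_{j+1}}\cdots v_{z_k}$ has the
coefficient $a(z_j)+\sum_{i<j}O(\kappa)\,a(z_i)$. Solving this triangular
system bounds $|a(z)|$ by $\kappa^C$ times the largest coefficient of $P_a$,
which proves the claim.

A polynomial $P$ of this kind with a coefficient of modulus at least $1$
satisfies $\PP(|P|\leq t)\leq Ct^\theta$. To see this by induction, write
$P=v_1P_1+P_0$ and let $t$ be small. The event $|P|\leq t$,
$|P_1|\geq t^{1/2}$ has probability at most $Ct^{1/2}$. If the large
coefficient belongs to $P_1$, the induction hypothesis finishes the argument.
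Otherwise it allows us to assume $|P_0|\geq t^{1/4}$, and then $|P|\leq t$ and
$|P_1|<t^{1/2}$ force $|v_1|\geq t^{-1/4}/2$, which is controlled by (H1).
Since all minors of $M$ are bounded by $(C\kappa+\max|v_z|)^{|B|}$, item (i)
follows.

\vspace{.1cm}

(ii) As a function of $v_x$,
\begin{equation}
\label{eq-pole}
X\;=\;X_0+\frac{A}{v_x-\beta_x}\;,
\qquad
A\;=\;\frac{P_aP_b}{(\det M_{B\setminus\{x\}})^2}\;,
\end{equation}
where $X_0$, $A$ and $\beta_x=v_x-\det M/\det M_{B\setminus\{x\}}$ do not
depend on $v_x$. By the above $\PP(|A|\leq t)\leq\kappa^Ct^\theta$, and
$\PP(|v_x-\beta_x|>1/t)\leq Ct^\nu$ by (\ref{eq-wegner}) and (H1). If
$|A|>t^{1/4}$, the set of $v_x$ with $|v_x-\beta_x|\leq t^{-1/4}$ and
$|F_0+X|\leq t$ has diameter at most $2t^{1/4}$. This proves (ii).

\vspace{.1cm}

(iii) We count eigenvalues as in Wegner's lower bound on the density of states
\cite{Weg}. By (H2) there are compact intervals $J_\pm\subset J$ of positive
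length with $\sup J_-<\inf J_+$ and $E-J_\pm\subset(-2d,2d)$. Let $J'$ be
their convex hull. Fix $r$ so large that $-\Delta_{QQ}$ has more than
$|B\setminus Q|$ eigenvalues between $E-\inf J_+$ and $E-\sup J_-$. This is
possible because their number grows like $r^d$. By interlacing, $M$ then has
more negative eigenvalues when $v_Q\in J_-^Q$ than when $v_Q\in J_+^Q$,
whatever $\Gamma$ and the remaining potential values are.

Draw two such configurations from $p$ conditioned on $J_-$ and $J_+$, and pass
from one to the other site by site. At some site $x\in Q$ the determinant
crosses zero, so that $\beta_x\in J'$. Each intermediate configuration has a
density at most $C$ with respect to $\PP$. Hence $\PP(\beta_x\in J')\geq c$
for some $x\in Q$. With probability at least $c/2$ one also has
$|A|\geq\kappa^{-C}$ in (\ref{eq-pole}). On this event $p$ is bounded below on
an interval of fixed length $2\epsilon$ centered at $\beta_x$. For any phase
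$\varphi$ there is thus a phase $\varphi'$ such that the average of
$1-\cos(uX+\varphi)$ over $v_x$ is at least
$$
c\,|uA|\int_{|uA|/\epsilon}^\infty
\big(1-\cos(t+\varphi')\big)\,\frac{dt}{t^2}
\;\geq\;c\,\min\{1,|uA|\}\;.
$$
Minimizing the full expectation over $\varphi$ gives (iii).
\hfill $\Box$

\begin{lemma}
\label{lem-compare}
Let $a,b\in\RR^\Omega$ be deterministic, $\xi=G_\Omega a$ and
$\chi=G_\Omega b$. If $B_y\subset\Omega$, then
$$
|a(y)|\;\preceq_1\;|\xi(y)|\;,
\qquad
|\xi(y)\chi(y)|\;\preceq_1\;|\langle a,G_\Omega b\rangle|\;.
$$
If all blocks centered on a shortest path from $y$ to $z\neq y$ lie in
$\Omega$, then $|\xi(y)|\preceq_{|y-z|}|\xi(z)|$.
\end{lemma}

\noindent {\bf Proof.} Use (\ref{eq-schur}) with $S=B=B_y$. As
$\PP(\kappa>t)\leq C/t$, a conditional probability bounded by
$\kappa^Ct^\theta$ has an average bounded by $Ct^{\theta'}$ with $\theta'>0$.
Thus (\ref{eq-wegner}) and Lemma \ref{lem-block} give
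$|\xi(x)|\preceq_1|a^B|\preceq_1|\xi(x')|$ for $x,x'\in Q_y$, as well as
$|a^B||b^B|\preceq_1|\langle a,G_\Omega b\rangle|$. Moreover $a^B(y)=a(y)$.
The last claim follows by chaining.
\hfill $\Box$

\vspace{.2cm}

Now fix $\Xx,\Yy$ as in Theorem \ref{theo-green} and let $a,b$ be their
indicator functions. Let $\Lambda_0$ and $\Lambda$ be the neighborhoods of
$\Xx\cup\Yy$ of radius $n^2$ and $2n^2$. Set
$$
F_\Omega\;=\;\langle a,G_\Omega b\rangle\;,
\qquad
f_\Omega\;=\;\log|F_\Omega|\;,
$$
and write $F,f,G$ when $\Omega=\Lambda$. Let $\vartheta_zf$ be the function
$f$ defined with $\Xx+z$ and $\Yy+z$, that is, its translate by $z$.

\begin{lemma}
\label{lem-reduce}
For all finite $\Omega\supset\Lambda_0$ and $1\leq|z|\leq n$:

\vspace{.1cm}

\noindent {\rm (i)} $\|f_\Omega\|_q\leq Cqn$ for $q\geq 1$.

\vspace{.1cm}

\noindent {\rm (ii)} $\|f_\Omega-f_{\Lambda_0}\|_2\leq Ce^{-cn}$.

\vspace{.1cm}

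\noindent {\rm (iii)}
$\|f_\Omega-\log\max_{x\in\Xx,y\in\Yy}|G_\Omega(x,y)|\,\|_2\leq C\log n$.

\vspace{.1cm}

\noindent {\rm (iv)} $\|f-\vartheta_zf\|_2\leq C|z|\log n$.
\end{lemma}

\noindent {\bf Proof.} For $x\in\Xx$ and $y\in\Yy$, Lemma \ref{lem-compare}
gives
$$
1\;\preceq_1\;|\chi(y)|\;\preceq_n\;|\chi(x)|\;\preceq_1\;|\xi(x)\chi(x)|
\;\preceq_1\;|F_\Omega|\;.
$$
Together with $|F_\Omega|\leq n^C\max|G_\Omega(x,y)|$ this implies (i).
Applying the lemma to the vectors $\delta_x$ and $b$ shows
$|G_\Omega(x,y)|\preceq_1|\chi(x)|$, whence (iii). The resolvent identity and
(H3) give $\EE|F_\Omega-F_{\Lambda_0}|^{s/2}\leq Ce^{-cn^2}$. By (i),
$|F_\Omega|$ is smaller than $e^{-c'n^2}$ only with probability $Ce^{-c''n}$,
so (ii) follows. For (iv), compute both functions in the volume $\Lambda+z$,
which is allowed by (ii). Then use (iii) and
$|G_\Omega(x,y)|\preceq_{|z|}|G_\Omega(x+z,y+z)|\preceq_{|z|}|G_\Omega(x,y)|$.
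\hfill $\Box$

\vspace{.2cm}

By (ii) and (iii), and Fatou's lemma if $\Omega=\GG$, Theorem \ref{theo-green}
is reduced to the bound $\Var(f)\leq C\varepsilon(n)n$. By (i), negligible
events contribute negligibly to the first two moments of $f$ and of its
increments. We will discard them freely.

\section{Exploration of weakly coupled sites}
\label{sec-explore}

This section concerns an abstract model. Let $S$ be a finite set, let
$a=(a_y)$ and $b=(b_y)$ have components in $\RR^k$, and let
$w=\oplus_{y\in S}w_y$ with symmetric $k\times k$ matrices $w_y$. Let $\Sigma$
be a symmetric matrix with $k\times k$ entries $\Sigma_{yz}$. We suppose
\begin{equation}
\label{eq-weak}
\|w_y\|\leq K\;,
\qquad
\|\Sigma\|_*=\max_y\sum_z\|\Sigma_{yz}\|\leq e^{-4\tau}\;,
\qquad
e^\tau\geq K\geq 100\;,
\end{equation}
and consider
$$
F(w)\;=\;F_0+\langle a,w(1-\Sigma w)^{-1}b\rangle\;.
$$
For invertible $w$, the operator in the last term is $(w^{-1}-\Sigma)^{-1}$,
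as in (\ref{eq-schur}). For $U\subset S$ let $w_U$ be $w$ on $U$ and zero
elsewhere. The amplitude scattered through $U$ is
$a[U]=(1-\Sigma w_U)^{-1}a$. Resumming the Neumann series shows that, for
$\Ll=S\setminus U$,
\begin{equation}
\label{eq-level}
F(w)\;=\;\tilde F_0
+\langle\tilde a,w_\Ll(1-\tilde\Sigma w_\Ll)^{-1}\tilde b\rangle\;,
\end{equation}
where $\tilde a$, $\tilde b$ and $\tilde\Sigma$ are the restrictions to $\Ll$
of $a[U]$, $b[U]$ and $(1-\Sigma w_U)^{-1}\Sigma$. These and $\tilde F_0$
depend only on $w_U$. Moreover $\|\tilde\Sigma\|_*\leq 2e^{-4\tau}$ and
$|\tilde b|_1\leq 2|b|_1$, where $|b|_1=\sum_y|b_y|$.

\vspace{.2cm}

Set $\alpha=\max|a_y|$ and $U_0=\emptyset$, and define the {\it levels} by
$$
\Ll_j\;=\;\big\{y\notin U_{j-1}\;:\;|a[U_{j-1}]_y|>\alpha e^{-j\tau}\big\}\;,
\qquad
U_j\;=\;U_{j-1}\cup\Ll_j\;.
$$
The level $\Ll_j$ is found by looking only at the $w_y$ in earlier levels.
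Therefore, if the $w_y$ are independent, then given $\Ll_1,\ldots,\Ll_j$ and
all $w_y$ outside $\Ll_j$, those in $\Ll_j$ still have their original product
law.

\begin{lemma}
\label{lem-levels}
For every $U\supset U_{j-1}$,
$$
|a[U]_y|\leq 3\alpha e^{-(j-1)\tau}\quad(y\notin U_{j-1})\;,
\qquad
|a[U]_y|\geq\tfrac12\,\alpha e^{-j\tau}\quad(y\in\Ll_j)\;.
$$
Furthermore, $F$ does not depend on the $w_y$ which belong to no level.
\end{lemma}

\noindent {\bf Proof.} Assume inductively that
$|a[U_{j-1}]_y|\leq 2\alpha e^{-(j-1)\tau}$ for $y\notin U_{j-1}$. The identity
$$
a[U]-a[U_{j-1}]\;=\;
(1-\Sigma w_U)^{-1}\,\Sigma\,w_{U\setminus U_{j-1}}\,a[U_{j-1}]
$$
bounds each component of the left side by
$4K\alpha e^{-(j+3)\tau}\leq\frac12\alpha e^{-j\tau}$. This gives both
inequalities and, for $U=U_j$, the induction step. If $U$ is the union of all
levels, then $a[U]$ vanishes off $U$, and (\ref{eq-level}) gives the last
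claim.
\hfill $\Box$

\vspace{.2cm}

The next lemma bounds the variance of $\log|F|$ by a small multiple of the
size of $\log|F|$. It is essential that the number of sites in a level does
not enter.

\begin{lemma}
\label{lem-variance}
Let $k=1$ and let $(w_y,w'_y)$ be independent exchangeable pairs. Suppose that
{\rm (\ref{eq-weak})} holds, that $|w_y-w'_y|\leq\delta$, and that each $w_y$
has a density bounded by $K$. Set $X=\alpha|b|_1/|F(w)|$ and
$h=\min\{\log^2K,(K\delta)^{1/16}\}$. Then
$$
\EE\big(\log|F(w)|-\log|F(w')|\big)^2
\;\leq\;C+C\,h\,\big(1+\tau^{-1}\|\log^+X\|_4\big)\;.
$$
\end{lemma}

\noindent {\bf Proof.} We may assume $\delta\leq 2K$. Let $\Pp$ be generated
by the unordered pairs. Given $\Pp$, the vectors $w$ and $w'$ have the same
law, so the left side is at most $4\,\EE\,\Var(\log|F(w)|\,|\,\Pp)$. Expand
this variance along the martingale which reveals one level after another. Let
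$w^j$ be obtained from $w$ by choosing anew, independently in each pair of
$\Ll_j$, one of the two values. The $j$th increment has a second moment at
most $\frac12\EE(\log|F(w)|-\log|F(w^j)|)^2$. By symmetry it is thus enough to
bound
\begin{equation}
\label{eq-sumlevels}
\sum_{j\geq 1}\EE\log^2(1+Z_j)\;,
\qquad
Z_j\;=\;\frac{|F(w)-F(w^j)|}{|F(w)|}\;.
\end{equation}

Fix $j$, condition on the levels up to $\Ll=\Ll_j$ and on $w$ off $\Ll$, and
use (\ref{eq-level}). Then $\partial_yF=\hat a_y\hat b_y$ with
$\hat a=(1-\tilde\Sigma w_\Ll)^{-1}\tilde a$, and similarly for $\hat b$. Let
$T=\sum_{i\geq 1}(K|\tilde\Sigma|)^i$, with absolute values taken entrywise.
This matrix is symmetric, with row sums and norm at most $4e^{-3\tau}$. By
Lemma \ref{lem-levels} the $|\tilde a_y|$ agree up to a factor $6e^\tau$.
Hence, on the whole cube $[-K,K]^\Ll$,
$$
|\hat a_y-\tilde a_y|\leq\tfrac14|\tilde a_y|\;,
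\qquad
|\hat b_y-\tilde b_y|\leq\beta_y:=\sum_zT_{yz}|\tilde b_z|\;.
$$
Set $A_y=\tilde a_y\tilde b_y$. If $A=0$, then $Z_j=0$. Otherwise note that
$\sum\tilde a_y^2\beta_y^2\leq 576\,e^{-4\tau}|A|^2\leq|A|^2/32$. This has two
consequences. First, $\sum_y\sup|\partial_yF|^2\leq C|A|^2$, so that the
Efron-Stein inequality gives
\begin{equation}
\label{eq-upper}
\EE\,|F(w)-F(w^j)|^2\;\leq\;C\delta^2|A|^2\;.
\end{equation}
Second, let $A'$ be the restriction of $A$ to the set $\Ll'$ of those $y$ with
$A_y\neq 0$ and $\beta_y\leq|\tilde b_y|/4$. Then $|A'|^2\geq|A|^2/2$, and
$\partial_yF/A_y\geq 1/2$ on the whole cube for $y\in\Ll'$.

We use this monotonicity to prove a small ball estimate (compare
\cite{AGKW}). Fix the $w_y$ off $\Ll'$. Write the others as increasing
functions of independent standard gaussians $g_y$. Because the densities are
bounded by $K$, these functions increase at a rate at least $ce^{-g_y^2/2}/K$.
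Let $e=A'/|A'|$ and $q(g)=\sum e_y^2g_y^2$. Along any line in direction $e$,
the function $F$ increases at a rate at least
$$
\frac{c\,|A|}{K}\sum_ye_y^2\,e^{-g_y^2/2}
\;\geq\;\frac{c\,|A|}{K}\;e^{-q(g)/2}\;,
$$
by Jensen's inequality. On such a line the set $\{q\leq\lambda\}$ is an
interval, and $\EE\,e^{q/4}\leq\sqrt2$. Therefore
$\PP(|F|\leq t|A|)\leq CKte^{\lambda/2}+2e^{-\lambda/4}$. Optimizing in
$\lambda$,
\begin{equation}
\label{eq-lower}
\PP(|F|\leq t|A|)\;\leq\;C(Kt)^{1/3}\;.
\end{equation}
By (\ref{eq-upper}), (\ref{eq-lower}) and the Cauchy-Schwarz inequality,
$\EE Z_j^{1/8}\leq C(K\delta)^{1/8}$. Consequently
$\EE\log^4(1+Z_j)\leq Ch^2$.

On the other hand, the bounds on $\partial_yF$ and Lemma \ref{lem-levels} show
$Z_j\leq CXe^{-(j-2)\tau}$. For $j\geq 4$ the $j$th term in
(\ref{eq-sumlevels}) is thus at most
$Ch\,\PP(\log X>j\tau/2)^{1/2}+Ce^{-(j-4)\tau}$, and the first three terms are
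at most $Ch$. Markov's inequality for the fourth moment of $\log^+X$ completes
the proof.
\hfill $\Box$

\section{Resampling of a separated set}
\label{sec-separated}

We return to the function $f$ and set
$$
\ell'\;=\;(\log n)^{8d+12}\;,
\qquad
K\;=\;(\ell')^{d/\nu}\;.
$$

\begin{proposi}
\label{prop-separated}
Let $(\log\log n)^2\leq\ell\leq(\log n)^{1/2}$, let $S\subset\Lambda$ be
$\ell$-separated and let $\delta\in(0,\infty]$. Suppose that $v'=v$ off $S$.
Suppose that the pairs $(v_y,v'_y)$, $y\in S$, are exchangeable, independent
of each other and of $v_{S^c}$, and satisfy $\PP(|v_y-v'_y|>\delta)\leq 1/K$.
Then
$$
\EE\big(f(v)-f(v')\big)^2\;\leq\;
C\,\frac{n}{\ell}\,\min\big\{\log^2K,(K^5\delta)^{1/16}\big\}
\;+\;\frac{C\,n}{\log^3n}\;.
$$
\end{proposi}

\noindent {\bf Proof.} As $\ell$ is much smaller than $\log n$, the weak
coupling condition (\ref{eq-weak}) fails at many places. We show that these
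places form a much sparser set, and apply Lemma \ref{lem-variance} separately
to that set and to the rest.

\vspace{.1cm}

{\it Step 1: bad sites.} Let $\beta_y=\Sigma^S_{yy}$, let $\Sigma$ be the
off-diagonal part of $\Sigma^S$, and set
$\rho_y=\sum_z|\Sigma_{yz}|e^{\mu|y-z|}$. By (H3),
$\EE\rho_y^s\leq Ce^{-2s\mu\ell}$. Call $y\in S$ {\it bad} if one of the
following occurs:
$$
\begin{array}{c}
\rho_y>e^{-\mu\ell}\;,
\qquad
\max\{|\beta_y|,|v_y|,|v'_y|\}>K/2\;,
\\[.2cm]
\min\{|v_y-\beta_y|,|v'_y-\beta_y|\}<1/K\;,
\qquad
|v_y-v'_y|>\delta\;,
\end{array}
$$
or if an auxiliary independent coin with success probability $1/K$ succeeds.
Each site is bad with probability at most $CK^{-\nu}=C(\ell')^{-d}$. Let $D$
be the set of bad sites. Given $v_{S^c}$ and $D$, the pairs are still
independent and exchangeable. Given $v_{S^c}$, a site is bad with probability
at least $1/K$, and it is good with probability either $0$ or at least $1/2$.
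So the conditional density of $v_y$ is at most $CK$ for bad $y$ and at most
$C$ for good $y$.

Let $\beta_y^\circ$ and $\rho_y^\circ$ be the same quantities for the volume
$\{x\in\Lambda:|x-y|\leq R\}$. By the resolvent identity and
(\ref{eq-typical}), they differ from $\beta_y$ and $\rho_y$ by at most $1/n$
outside a negligible event. Every bad site then satisfies the above conditions
with $\beta_y^\circ,\rho_y^\circ$ and with the thresholds relaxed by a factor
$2$. These modified events still have probability at most $C(\ell')^{-d}$, and
they are independent for sites at mutual distance larger than $2R$. Split a
ball of radius $2\ell'$ into $CR^d$ sets which are $3R$-separated. In each of
them the expected number of such events is at most $C$, so more than $\log^2n$
of them occur only with negligible probability.

Let $D'=\{y\in S:\dist(y,D)\leq R\}$ and $N=\lceil(\log n)^{4d+3}\rceil$. It
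follows that, outside a negligible event, each ball of radius $\ell'$ contains
fewer than $N$ sites of $D'$. Then $D'$ is a union of $N$ classes which are
$\ell'$-separated and determined by $D$. We pass from $v$ to $v'$ by
exchanging the pairs first on $S_1=S\setminus D'$ and then on one class after
another. As $D$ is invariant under such exchanges, every intermediate
configuration has the same law as $v$.

\vspace{.1cm}

{\it Step 2: exchange on $S_1$.} Condition on $D$ and on $v$ off $S_1$, and
set $w_y=(v_y-\beta_y)^{-1}$. Eliminating $D'$ gives
$$
V_{S_1}-\Sigma^{S_1}\;=\;w_{S_1}^{-1}-\Sigma'\;,
\qquad
\Sigma'\;=\;\Sigma_{S_1S_1}+\Sigma_{S_1D'}\,\Nn\,\Sigma_{D'S_1}\;,
$$
where $\Nn$ is the inverse of the restriction of $V_S-\Sigma^S$ to $D'$. Let
$\zeta(u)=\sum_z|\Nn_{uz}|$. By (\ref{eq-wegner}) and the bounds on the
conditional densities, $\zeta\leq\Xi$ outside a negligible event. For
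$u\in D'\setminus D$ one has
$\zeta(u)\leq K+K\sum_{z\in D'}|\Sigma_{uz}|\zeta(z)$. The function
$\psi(u)=2K+\Xi\,e^{-\mu\dist(u,D)}$ satisfies
$\sum_z|\Sigma_{uz}|\psi(z)\leq e^{-\mu\ell}\psi(u)$ at all good sites, and
$Ke^{-\mu\ell}\leq 1/2$. Looking at a maximum of $\zeta/\psi$ shows
$\zeta\leq\psi$ on $D'$. For $y\in S_1$ we obtain
$$
\sum_{u\in D'}|\Sigma_{yu}|\,\zeta(u)\;\leq\;e^{-\mu\ell}\psi(y)
\;\leq\;3Ke^{-\mu\ell}\;.
$$
Moreover $\sum_{y\in S_1}|\Sigma_{zy}|\leq 1$ for all $z\in D'$. This is clear
for good $z$, and for bad $z$ each term is at most $e^{-\mu R}$. Hence
$\|\Sigma'\|_*\leq 4Ke^{-\mu\ell}$.

On $S_1$ one has $K^{-1}\leq|w_y|\leq K$ and $|w_y-w'_y|\leq K^2\delta$, and
the density of $w_y$ is at most $CK^2$. So Lemma \ref{lem-variance} applies
with the constants $K^3$ and $K^2\delta$ and with $\tau=\mu\ell/5$. By
(\ref{eq-schur}) and (\ref{eq-typical}), the vector
$a^{S_1}=(V_{S_1}-\Sigma^{S_1})(Ga)_{S_1}$ has $\ell^1$ norm at most $\Xi^2$,
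and so does $b^{S_1}$. By Lemma \ref{lem-reduce}(i) and Jensen's inequality,
the conditional $L^4$ norm of $\log^+X$ thus has expectation at most $Cn$.
This step therefore contributes the first term of the proposition, up to an
additive constant.

\vspace{.1cm}

{\it Step 3: exchange on a class $S'$.} Condition on $D$ and on all variables
off $S'$. Outside a negligible event, (\ref{eq-typical}) and
$|G(y,y)|\geq\Xi^{-1}$ hold both before and after the exchange. The latter
follows from $G(y,y)^{-1}=v_y-\Sigma^{\{y\}}$. Since $\ell'\geq R$, the matrix
$G_{S'S'}$ can be inverted by a Neumann series around its diagonal. Hence
$V_{S'}-\Sigma^{S'}$ differs from $\mbox{diag}(G(y,y)^{-1})$ by at most
$e^{-\mu\ell'}$ in the norm $\|\cdot\|_*$. In particular this bounds the
off-diagonal part of $\Sigma^{S'}$. It also shows that
$w_y=(v_y-\Sigma^{S'}_{yy})^{-1}$ and the corresponding $w'_y$ have moduli in
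$[(2\Xi)^{-1},2\Xi]$ for all $y\in S'$.

This last event is a product of symmetric conditions on the pairs. Its
conditional probability is at least $1/2$ outside a negligible event, and we
condition on it as well. The $w_y$ then have densities at most $\Xi^3$, and as
in Step 2 the vectors $a^{S'},b^{S'}$ have $\ell^1$ norm at most $\Xi^2$.
Lemma \ref{lem-variance}, with $\Xi^3$ in place of $K$ and $\tau=\mu\ell'/4$,
bounds the second moment of the increment of $f$ by $Cn\log^3n/\ell'$. By the
triangle inequality all $N$ classes together contribute at most
$CN^2n\log^3n/\ell'\leq Cn/\log^3n$.
\hfill $\Box$

\section{Estimates on the influences}
\label{sec-influence}

Let $\EE_y$ be the average over $v_y$ and let $I_y=\|f-\EE_yf\|_1$ be the
influence of the site $y$. The next result says that the influences add up
essentially as if they were carried by a single path.

\begin{proposi}
\label{prop-influence}
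Let $2\leq\kappa_0\leq n$. There are $I'_y,I''_y\geq 0$ with
$I_y\leq I'_y+I''_y$ such that for all $x\in\GG$ and $1\leq m\leq n$
$$
\sum_yI'_y\leq n\,(\kappa_0\log n)^C\;,
\qquad
\sum_{|y-x|\leq m}I'_y\leq m\,(\kappa_0\log n)^C\;,
\qquad
\sum_y(I''_y)^2\leq\frac{n\,(\log n)^C}{\kappa_0}\;.
$$
\end{proposi}

The proof uses two inequalities of Esseen \cite[Chapters 1 and 2]{Pet}. If the
$X_z$ are independent, $X'_z$ are independent copies, and
$\Qq(t)=\sup_x\PP(|\sum X_z-x|\leq t)$, then
\begin{equation}
\label{eq-esseen}
\Qq(t)\leq Ct\int_{|u|\leq 1/t}\prod_z|\EE\,e^{\imath uX_z}|\,du\;,
\qquad
\Qq(t)\leq C\Big(\sum_z\EE\min\{1,(X_z-X'_z)^2/t^2\}\Big)^{-1/2}.
\end{equation}

\noindent {\bf Proof.} For $y\notin\Lambda_0$, Lemma \ref{lem-reduce}(ii)
gives $I_y\leq Ce^{-cn}$, and we put this into $I''_y$. The set $\Lambda_0$ is
a union of $CR^d$ sets which are $R$-separated, so it suffices to treat one
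such set $S$.

Condition on the potential outside the union of the blocks $B_y$, $y\in S$,
and apply (\ref{eq-schur}) to this union. The diagonal blocks of the resulting
matrix are matrices $M_y$ as in Section \ref{sec-block}, with constants
$\kappa_y$ satisfying $\PP(\kappa_y>t)\leq C/t$. Set $w_y=M_y^{-1}$ and
$\tau=\mu R/4$. Outside a negligible event, the off-diagonal part satisfies
$\|\Sigma\|_*\leq e^{-4\tau}$, and $\kappa_y$, $\|w_y\|$, $\|M_y\|$, $\alpha$
and $|b|_1$ are at most $\Xi$. Here $a,b$ now denote the effective vectors in
(\ref{eq-schur}). We run the exploration of Section \ref{sec-explore} with
$K=\Xi$. In doing so we replace $w_y$ by $0$ if its norm exceeds $\Xi$, which
happens only on a negligible event.

Call $y$ {\it regular} if $\kappa_y\leq\kappa_0$. Let $f^y$ be the value of
$f$ after resampling the potential in $B_y$. Then $I_y\leq 2\,\EE|f-f^y|$. We
define $I'_y$ and $I''_y$ as the contributions to the right side of the events
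that $y$ is regular and that it is not.

\vspace{.1cm}

{\it Step 1: number of levels.} If $y\notin U_j$, then (\ref{eq-level}) with
$\Ll=\{y\}$ and Lemma \ref{lem-levels} show that resampling $B_y$ changes $F$
by at most $\Xi^Ce^{-j\tau}$. By Lemma \ref{lem-reduce}(i),
$|F|\geq e^{-nR}$ outside a negligible event. Hence only the first $Cn$ levels
contribute more than a negligible amount.

Next, the restriction of $G$ applied to the indicator of $\Xx$ to the block
$B_y$ equals $w_y\,a[S]_y$. By Lemma \ref{lem-compare}, its norms at two sites
$y$ within distance $2m$ agree up to a factor $e^{mR}$, outside a negligible
event. By Lemma \ref{lem-levels}, a ball of radius $m$ then meets at most $Cm$
levels. Note that the event that $\Ll_j$ meets the ball is determined before
the $w_y$ in $\Ll_j$ are revealed.

\vspace{.1cm}

{\it Step 2: one level.} Condition on the levels up to $\Ll=\Ll_j$ and on
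everything outside the blocks of $\Ll$. In the notation of (\ref{eq-level})
set
$$
X_y=\langle\tilde a_y,w_y\tilde b_y\rangle\;,
\qquad
A_y=|\tilde a_y|\,|\tilde b_y|\;,
\qquad
A=\max_{y\in\Ll}A_y\;,
\qquad
F_{\rm lin}=\tilde F_0+\sum_{y\in\Ll}X_y\;.
$$
We take the untruncated $w_y$ here, and the $X_y$ are independent. We may
assume $A>0$. Since the $|\tilde a_y|$ agree up to a factor $6e^\tau$, outside
a negligible event one has
$$
|F-F_{\rm lin}|\;\leq\;C\,\Xi^2e^{-3\tau}\sum_yA_y\;\leq\;e^{-2\tau}A\;,
\qquad
|X_y|\;\leq\;\Xi A\;,
\qquad
|F_{\rm lin}|\;\geq\;e^{-\tau}A\;.
$$
The last bound is Lemma \ref{lem-block}(ii) for a block with $A_y=A$. The same
bounds hold after resampling a block. Let $X'_y$ be an independent copy of
$X_y$ and recall that $\log(1+Z)\leq C\tau\min\{1,Z\}$ for $Z\leq e^{2\tau}$.
By symmetry, and up to negligible terms,
\begin{equation}
\label{eq-dyadic}
\EE|f-f^y|\;\leq\;
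C\tau\;\EE\min\Big\{1,\frac{|X_y-X'_y|}{|F_{\rm lin}|}\Big\}
\;\leq\;C\tau\sum_te_y(t)\,\Qq_y(t)\;.
\end{equation}
Here $t$ runs through the $C\tau$ dyadic multiples of $A$ between $e^{-\tau}A$
and $e^{2\tau}A$, $e_y(t)=\EE\min\{1,|X_y-X'_y|/t\}$, and $\Qq_y$ is the
concentration function of $\sum_{z\neq y}X_z$.

By (\ref{eq-wegner}), $\PP(|X_y|>\lambda A_y)\leq C/\lambda$, so
$e_y(t)\leq C\tau\min\{1,A_y/t\}+e^{-\tau}$. For regular $z$ and
$|u|\leq 1/t$, Lemma \ref{lem-block}(iii) gives
$$
|\EE\,e^{\imath uX_z}|\;\leq\;
\exp\big(-\kappa_0^{-C}\,t|u|\,\min\{1,A_z/t\}\big)\;.
$$
The first inequality in (\ref{eq-esseen}) and $\Qq_y\leq 1$ now imply
$$
\Qq_y(t)\;\leq\;\kappa_0^C\,
\Big(1+\sum_{z\;{\rm regular}}\min\{1,A_z/t\}\Big)^{-1}\;.
$$
Thus the sum of (\ref{eq-dyadic}) over the regular $y\in\Ll$ is at most
$\tau^3\kappa_0^C$. Together with Step 1 this proves the two bounds on $I'$.

For the other sites set $d_y(t)=\EE\min\{1,(X_y-X'_y)^2/t^2\}$. Then
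$e_y\leq d_y^{1/2}$, and $\Qq_y\leq C(1+\sum_zd_z)^{-1/2}$ by the second
inequality in (\ref{eq-esseen}). For deterministic weights $\eta_y\geq 0$, the
Cauchy-Schwarz inequality and (\ref{eq-dyadic}) give
$$
\sum_{y\in\Ll\;{\rm not\;regular}}\eta_y\,\EE|f-f^y|\;\leq\;
C\tau^2\Big(\sum_{y\in\Ll\;{\rm not\;regular}}\eta_y^2\Big)^{1/2}\;.
$$
Sum over the $Cn$ levels, apply the Cauchy-Schwarz inequality once more and
remove the conditioning. As $y$ fails to be regular with probability at most
$C/\kappa_0$, we get $\sum\eta_yI''_y\leq C\tau^2(n/\kappa_0)^{1/2}|\eta|$.
The choice $\eta=I''$ finishes the proof.
\hfill $\Box$

\section{Variance of the Green function}
\label{sec-green}

We now prove Theorem \ref{theo-green}. The variance of $f$ will be split into
a fine part, a part of high degree and a part of low degree.

\vspace{.2cm}

First we average over translates, following \cite{BKS}. Let $m=n^{1/7}$ and
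let $\tilde f$ be the average of $\vartheta_zf$ over $|z|\leq m$. This ball
has at least $cm^d$ points because $W\geq n^{1/6}$. By Lemma
\ref{lem-reduce}(iv),
\begin{equation}
\label{eq-average}
\|f-\tilde f\|_2\;\leq\;Cm\log n\;.
\end{equation}
The influence $\tilde I_y$ of $y$ on $\tilde f$ is at most the average of the
$I_{y-z}$. By Proposition \ref{prop-influence}, the averages of $I'$ are at
most $m^{1-d}(\kappa_0\log n)^C$ and their sum is at most
$n(\kappa_0\log n)^C$. Averaging does not increase the $\ell^2$ norm of $I''$.
Hence
\begin{equation}
\label{eq-smallinfl}
\sum_y\tilde I_y^2\;\leq\;
n\,m^{1-d}(\kappa_0\log n)^C+\frac{n\,(\log n)^C}{\kappa_0}
\;\leq\;n^{1-c_1}
\end{equation}
for some $c_1>0$, if $\kappa_0$ is a small power of $n$. This is the place
where $d\geq 2$ is needed.

\vspace{.2cm}

Let $K$ be as in Section \ref{sec-separated}. Divide $\RR$ into $N_0$
intervals of probability $1/N_0$, and let $\bar v_y$ be the interval
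containing $v_y$. If $v'_y$ is a conditionally independent copy of $v_y$ given
$\bar v_y$, then for all $t,\delta>0$
$$
\PP(|v_y-v'_y|>\delta)\;\leq\;\frac{2t/\delta+2}{N_0}+\PP(|v_y|>t)\;.
$$
We take $\delta=K^{-21}$, and $N_0$ as the integer part of a fixed power of
$K$, so large that this probability is at most $1/K$. Then set
$$
\ell\;=\;c_2\Big(\frac{\log n}{\log\log n}\Big)^{1/d}\;,
\qquad
\omega\;=\;\#\{z\in\GG:|z|<\ell\}\;,
$$
with $c_2>0$ so small that $(N_0\log n)^\omega\leq n^{c_1/2}$. For any
function $u$ of the potential write $\bar u=\EE(u\,|\,\bar v)$ and
$u^<=\sum_{0<|T|<\omega}u_T$. The map $u\mapsto\bar u$ is a contraction which
commutes with the Efron-Stein projections. Therefore
\begin{equation}
\label{eq-split}
\Var(f)\;\leq\;\EE\,\Var(f\,|\,\bar v)
\;+\;\sum_{|T|\geq\omega}\|f_T\|_2^2\;+\;\|\bar f^<\|_2^2\;.
\end{equation}

For the first term, split $\Lambda$ into $C\ell^d\leq C\log n$ sets which are
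$\ell$-separated. Apply the Efron-Stein inequality given $\bar v$, and
Proposition \ref{prop-separated} with $\delta=K^{-21}$ to each of these sets.
The result is at most $C\log n\,(n/K+n/\log^3n)\leq Cn/\log^2n$.

\vspace{.2cm}

For the second term, give the sites of $\GG$ independent uniform labels. Let
$S$ be the set of $y\in\Lambda$ whose label is the smallest one at distance
less than $\ell$ from $y$. This set is $\ell$-separated. One has
$\PP(y\in S)=1/\omega$ and $\PP(y,z\in S)\leq 2/\omega^2$ for $y\neq z$. By
the second moment method, $S$ meets any given $T\subset\Lambda$ with
$|T|\geq\omega$ with probability at least $1/3$. Now (\ref{eq-ES}) and
Proposition \ref{prop-separated}, with independent $v_y,v'_y$ and
$\delta=\infty$, give
$$
\sum_{|T|\geq\omega}\|f_T\|_2^2\;\leq\;
3\,\sup_S\,\EE\,\Var(f\,|\,v_{S^c})
\;\leq\;C\,\frac{n}{\ell}\,(\log\log n)^2\;\leq\;C\,\varepsilon(n)\,n\;.
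$$

For the third term we use hypercontractivity \cite[Section 10.3]{OD}. A
function $u$ of independent variables uniform on $N_0$ points, with $u_T=0$
for $|T|>\omega$, satisfies $\|u\|_q\leq(qN_0)^{\omega/2}\|u\|_2$ for
$q\geq 2$. Take $q=\log n$. By duality and H\"older's inequality, any function
$u$ of $\bar v$ then satisfies, for every fixed $N$,
$$
\|u^<\|_2\;\leq\;n^{c_1/4}\,\|u\|_1^{1-2/q}\,\|u\|_2^{2/q}
\;\leq\;e^{2N}n^{c_1/4}\big(\|u\|_1+n^{-N}\|u\|_2\big)\;.
$$
Let $\phi=\EE(\tilde f\,|\,\bar v)$ and apply this to $u=\phi-\EE_y\phi$, for
which $\|u\|_1\leq\tilde I_y$ and $\|u\|_2\leq Cn$. There are at most $n^C$
relevant sites $y$, so for large $N$ the bound (\ref{eq-smallinfl}) gives
$$
\|\phi^<\|_2^2\;\leq\;\sum_y\|(\phi-\EE_y\phi)^<\|_2^2
\;\leq\;C\,n^{1-c_1/2}\;.
$$
By (\ref{eq-average}), $\|\bar f^<\|_2\leq\|\phi^<\|_2+Cm\log n$. All three
terms in (\ref{eq-split}) are thus at most $C\varepsilon(n)n$, and Theorem
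\ref{theo-green} is proved.
\hfill $\Box$

\section{Variance of the Landauer conductance}
\label{sec-land}

It remains to prove Theorem \ref{theo-main}. For $i<j$ set
$$
Y_{ij}\;=\;\log\|\Pi_iG_{[i,j]}\Pi_j\|_{\rm HS}\;,
$$
which depends only on the potential in $[i,j]$. We first check that boundary
conditions matter little. Let $\Gg_0$ be the compression of $G_{[i,j]}$ to the
two end layers. Attaching leads, or further layers of the cylinder, replaces
it by $\Gg_1=(\Gg_0^{-1}-\Sigma)^{-1}$, where $\Sigma$ commutes with $\Pi_i$.
Hence
$$
[\Gg_1,\Pi_i]=(1+\Gg_1\Sigma)[\Gg_0,\Pi_i](1+\Sigma\Gg_1)\;,
\qquad
[\Gg_0,\Pi_i]=(1-\Gg_0\Sigma)[\Gg_1,\Pi_i](1-\Sigma\Gg_0)\;.
$$
The matrices $\Gg_0,\Gg_1$ are symmetric, so the Hilbert-Schmidt norm of each
commutator is $\sqrt2$ times that of the off-diagonal block. The norms of
$\Gg_0$, $\Gg_1$ and $\Sigma$ exceed $t$ with probability at most $W^C/t$. For
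added layers this follows from (\ref{eq-wegner}), and for leads
$\Sigma=\imath$ and $\|\Gg_1\|\leq 1$. Consequently, for every finite interval
$I\supset[i,j]$,
\begin{equation}
\label{eq-boundary}
\big\|\log g-2Y_{1L}\big\|_2\leq C\log W\;,
\qquad
\big\|\log\|\Pi_iG_I\Pi_j\|_{\rm HS}-Y_{ij}\big\|_2\leq C\log W\;.
\end{equation}

The bound $\EE\log g\leq-cL$ now follows from (H3) and Jensen's inequality.
Next let $\Xx,\Yy$ be the layers $1$ and $L$, let $n=L+dW$ and let $I$ be
long. Lemma \ref{lem-reduce}, which does not use $W\geq n^{1/6}$, gives
$\EE\log g\geq-CL$. If $W\leq L\leq 2W^5$, then Theorem \ref{theo-green}
applies and gives
\begin{equation}
\label{eq-short}
\Var(Y_{1L})\;\leq\;C\,\varepsilon(W)\,L\;.
\end{equation}

For longer samples we show that $Y$ is almost additive. Let $i<j<k-1$, let $I$
extend far beyond $[i,k]$, and let $I'$ be its part up to layer $j$. The
resolvent identity gives
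$\Pi_iG_I\Pi_k=\Pi_iG_{I'}\Pi_j\,\Delta\,\Pi_{j+1}G_I\Pi_k$, which bounds
$Y_{ik}$ from above. Conversely, for sites $x,y,y',z$ in the layers
$i,j,j+1,k$, Lemma \ref{lem-compare} shows
$$
|G_I(x,y)\,G_I(y',z)|\;\preceq_W\;|G_I(x,y)\,G_I(y,z)|
\;\preceq_1\;|G_I(x,z)|\;.
$$
Taking the maximum over these sites and using (\ref{eq-boundary}),
$$
\|Y_{ik}-Y_{ij}-Y_{j+1,k}\|_2\;\leq\;CW\log W\;.
$$
The variables $Y_{ij}$ and $Y_{j+1,k}$ are independent. Let $s_l$ be the
largest standard deviation of $Y_{1L}$ for $2^lW^5\leq L\leq 2^{l+1}W^5$.
Cutting a sample in the middle gives $s_{l+1}\leq\sqrt2\,s_l+CW^2$, so that
$s_l^2\leq C\,2^l(s_0^2+W^4)$. By (\ref{eq-short}),
$s_0^2+W^4\leq C\varepsilon(W)W^5$. Thus (\ref{eq-short}) holds for all
$L\geq W$, and (\ref{eq-boundary}) completes the proof of Theorem
\ref{theo-main}.
\hfill $\Box$

\end{document}
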